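\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\cJ}{\mathcal J}
\newcommand{\av}{\omega_{\mathrm{av}}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\sech}{sech}

\title[Unstable minimal spheres in every K3 surface]{Unstable minimal spheres with degree-1 Gauss lift for every hyperk\"ahler metric on the K3 manifold}
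\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every hyperk\"ahler metric on the K3 manifold contains infinitely many embedded unstable minimal 2-spheres with self-intersection $-4$, or equivalently with positive Gauss lift of degree 1. Foscolo and Trinca found such spheres for certain highly symmetric metrics near a collapsed limit. Here the metric is arbitrary and stays fixed, and the gluing parameter is the area. We join by a catenoidal neck two holomorphic spheres which wind many times around the fibres of an elliptic fibration.
\end{abstract}
\maketitle

\section{Introduction}

A hyperk\"ahler 4-manifold has a 2-sphere of compatible complex structures, and a curve which is holomorphic for one of them minimises area. Its other minimal surfaces are much harder to find. In a flat 4-torus none of them is stable, by Micallef \cite{Mi}. On the K3 manifold, Micallef--Wolfson \cite{MW} found a hyperk\"ahler metric with an area minimiser that is not a sum of holomorphic curves. Foscolo \cite{Fo} then found metrics close to a 3-dimensional limit that contain a strictly stable non-holomorphic sphere.

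The basic invariant of an oriented minimal surface $\Sigma$ is its positive Gauss lift $a\colon\Sigma\to S^2$, which records, up to sign, the complex structure preserving each tangent plane. This map is holomorphic by Eells--Salamon \cite{ES}. For an embedded sphere, Webster's formula \cite{We} reads
\begin{equation}\label{eq:webster}
2\deg a+2+[\Sigma]\cdot[\Sigma]=0 .
\end{equation}
Degree 0 corresponds to holomorphic $(-2)$-curves. The first non-holomorphic case, which includes Foscolo's stable spheres, is degree 1 and self-intersection $-4$.

Foscolo--Trinca \cite{FT} showed that spheres of degree 1 can also be unstable. Their examples lie in the multi-Taub--NUT space whose centres are the vertices of a large square, and in a four-parameter family of K3 metrics which are almost collapsed and invariant under a large finite group. Collapse supplies their gluing parameter and symmetry removes the obstructions. The moduli space of hyperk\"ahler metrics on the K3 manifold has dimension 58. We show that unstable spheres of degree 1 exist at every point of it.

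\begin{theorem*}
Every hyperk\"ahler metric on the K3 manifold contains infinitely many embedded unstable minimal $2$-spheres with self-intersection $-4$ and positive Gauss lift of degree $1$. They represent infinitely many homology classes.
\end{theorem*}

A more precise statement is Theorem \ref{thm:main}. To our knowledge, the existence of even one non-holomorphic minimal sphere was not known for an arbitrary hyperk\"ahler metric on the K3 manifold.

\begin{remark*}
By Hitchin \cite{Hi}, the theorem covers all Einstein metrics on the K3 manifold. As in \cite{FT}, we bound the Morse index only from below. We do not decide whether every such metric also contains a \emph{stable} sphere of degree 1.
\end{remark*}

Since the metric cannot degenerate, we let the surfaces degenerate. In Section \ref{sec:ambient} we show that some compatible complex structure has an elliptic fibration close to an explicit model. This uses mixing on a homogeneous space, in the manner of Eskin--McMullen \cite{EM}. Homogeneous dynamics was applied to K3 periods by Verbitsky \cite{Ve}, and to fibrations in twistor families by Filip \cite{Fi}. Over an annulus in the base, our fibration has a holomorphic symplectic circle action. The action need not be close to an isometric one, but after averaging the K\"ahler form it has a moment map to $\R^3$, defined on a covering space.

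In Section \ref{sec:approx} we consider the circle-invariant spheres over two almost vertical segments in $\R^3$, of length comparable to a large integer $n$. They are almost tangent to the fibres, so they are almost minimal whatever the metric is. They are analogues of the spheres of Lotay--Oliveira \cite{LO} in Gibbons--Hawking spaces and of Picard--Trinca \cite{PT} in collapsing K3 surfaces. The relation between affine segments in the base of an elliptic K3 surface and holomorphic discs was studied by Lin \cite{Li}.

In Section \ref{sec:perturb} we pull the two spheres towards each other and join them by a catenoid of size $n^{-2}$, as in doubling constructions (see \cite{Ka}). The four translations of the catenoid obstruct the gluing. We remove the obstruction by the standard device of minimising the area over the position of the neck. The minimising property is then used a second time, to prove embeddedness. Section \ref{sec:appl} contains two applications.

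\section{The ambient space}\label{sec:ambient}

Throughout, $(M,g)$ is the K3 manifold with an arbitrary hyperk\"ahler metric.

\subsection{The slope of a surface}
Let $J$ be a compatible complex structure, with K\"ahler form $\omega$ and holomorphic 2-form $\Omega$, so that $(\omega,\Re\Omega,\Im\Omega)$ is a hyperk\"ahler triple. For an immersion $u$ of an oriented surface with $u^*\omega>0$, define the \emph{slope} $\tau$ by $u^*\Omega=\tau\,u^*\omega$. Set
\[
\omega_\tau=\frac{\omega+\Re(\bar\tau\Omega)}{\sqrt{1+|\tau|^2}},\qquad \zeta(\tau)=\frac{\tau}{1+\sqrt{1+|\tau|^2}} .
\]
The tangent plane is calibrated by $\omega_\tau$, and $\zeta(\tau)$ is the stereographic coordinate of this form. Let $\partial_u$ be the $(1,0)$-part of $d$ for the induced conformal structure. The Eells--Salamon correspondence \cite{ES} rests on the following pointwise fact: $\partial_u\zeta(\tau)$ is the image of the mean curvature vector under a linear isomorphism depending smoothly on the tangent plane.

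For a constant $\theta\in\C$ we define the \emph{excess} $\mathcal E_\theta(u)=\Area(u)-\int u^*\omega_\theta$. Where $\tau$ and $\theta$ are small, its integrand is
\begin{equation}\label{eq:excess}
\big(\tfrac12+O(|\tau|^2+|\theta|^2)\big)\,|\tau-\theta|^2\,dA .
\end{equation}

\subsection{An elliptic fibration}

\begin{proposition}\label{prop:fibration}
After rescaling $g$, one can choose $J$ and $\Omega$ so that the following holds. There are an open set $X\subset M$, a flat annulus $B=\{b_1<\Im s<b_2\}/\varpi\Z$ with $\varpi>0$, and a proper holomorphic genus one fibration $\pi\colon X\to B$ with fibres of area $2\pi$, such that:
\begin{enumerate}
\item there are exactly four singular fibres, each irreducible with one node, and they lie over points with distinct imaginary parts;
\item the real vector field $K$ defined by $\Omega(\cdot,K)=ds$ generates an action of $\R/2\pi\Z$ which preserves $J$, $\Omega$ and $\pi$, and is free away from the nodes.
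\end{enumerate}
All of this extends over a slightly larger annulus.
\end{proposition}

\begin{proof}
\emph{The model.} Let $t\colon\C/(\Z+14i\Z)\to\PP^1$ be the quotient by $s\mapsto-s$. It embeds the annulus $B_0=\{1\le\Im s\le6\}/\Z$. Choose $\infty$ outside $B_0$ and away from the branch points. Then $ds=dt/\sqrt{p_4(t)}$ for a quartic $p_4$. Let $p_{12}$ be a polynomial of degree 12, coprime to $p_4$, with simple roots, whose roots in $B_0$ are exactly $s=2i,3i,4i,5i$. For small $c\neq0$ consider the Weierstrass fibration
\[
X_0:\quad y^2=x^3+p_4(t)x^2+c\,p_{12}(t),
\]
an instance of Sen's limit \cite{Se}. The discriminant $-cp_{12}(4p_4^3+27cp_{12})$ has 24 simple roots, four of them in $B_0$. So $X_0$ is an elliptic K3 surface with nodal singular fibres, and its 2-form is $dt\wedge dx/y$.

Over $B_0$, a fixed small circle $|x|=x_0$ lifts to a smooth family of simple loops $\gamma$ in the fibres, avoiding the nodes. As $c\to0$ we have $\oint_\gamma dx/y\to2\pi i/\sqrt{p_4}$. Hence, up to a constant, the holomorphic 1-form obtained by integrating the 2-form along $\gamma$ is close to $ds$. Its primitive identifies a slightly smaller annulus with a flat one, in which the four singular values still have distinct imaginary parts. Fix such a $c$.

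Let $F$ be the fibre class. Since $h^1(\mathcal O(F))=h^2(\mathcal O(F))=0$, the pencil $|F|$ extends to every small deformation $X'$ of $X_0$ on which $F$ remains of type $(1,1)$. The nodes, the loops $\gamma$ and the flat annulus all persist. For any holomorphic volume form $\Omega$ on $X'$, redefine $s$ by $2\pi\,ds=\oint_\gamma\Omega$. On a smooth fibre, $K$ is then the translation field whose time-$2\pi$ orbits represent $\gamma$. This class is primitive, so the action is free on smooth fibres. At a node the action is effective and preserves $\Omega$, so its weights are $(1,-1)$. It is therefore free on the rest of the nodal fibre too. Rotating $\Omega$ makes $\varpi$ positive. It remains to find $J$ such that $(M,J)$ is biholomorphic to such an $X'$.

\emph{Finding $J$.} Identify the lattices $H^2(M;\Z)$ and $H^2(X_0;\Z)$. Let $\Pi$ be the positive 3-plane spanned by the hyperk\"ahler triple of $g$, and let $Q_0\subset F^\perp$ be the period 2-plane of $X_0$. Every oriented 2-plane in $\Pi$ is the period of a compatible complex structure. By the Torelli theorems \cite[Chapters 6 and 7]{Hu}, every oriented 2-plane near $Q_0$ is the period of a small deformation of $X_0$, and K3 surfaces with Hodge isometric $H^2(\cdot\,;\Z)$ are biholomorphic. So it suffices to find a lattice isometry $\phi$ for which $\phi\Pi\cap F^\perp$ is arbitrarily close to $Q_0$.

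Let $\mathbf G=SO_0(3,19)$. Its integral points form a lattice $\mathbf G_\Z$. Choose a real null vector $F'\perp Q_0$ with $F\cdot F'=1$, and put
\[
\Pi_0=Q_0\oplus\R(F+F'),\qquad \Pi_\infty=Q_0\oplus\R F' .
\]
Write $\Pi=g_0\Pi_0$ with $g_0\in\mathbf G$. Let $a_t\in\mathbf G$ multiply $F'$ by $e^t$ and $F$ by $e^{-t}$, and fix their orthogonal complement. By the Howe--Moore theorem \cite{HM}, $a_t$ is mixing on $\mathbf G_\Z\backslash\mathbf G$. Hence, given a neighbourhood $\mathcal U$ of the identity, for all large $t$ there are $\phi\in\mathbf G_\Z$ and $g_1,g_2\in\mathcal U$ with $\phi g_0=g_1a_tg_2$.

The plane $g_2\Pi_0$ has a basis $x_1,x_2,x_3$, where $x_1,x_2\in F^\perp$ are close to a basis of $Q_0$ and $x_3\cdot F=1$. The vectors $a_tx_1,a_tx_2$ stay close to that basis, and $e^{-t}a_tx_3\to F'$. So $\phi\Pi=g_1a_tg_2\Pi_0$ is as close to $\Pi_\infty$ as we wish. Since $\Pi_\infty$ meets $F^\perp$ transversely in $Q_0$, the proof is complete.
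\end{proof}

\subsection{The moment map}
Let $\av$ be the average of $\omega|_X$ under the circle action. It is a K\"ahler form cohomologous to $\omega$. The orbit space of each fibre is a circle, on which the closed form $\av(\cdot,K)$ has period 1. Pull $X$ back to the strip $\tilde B=\{b_1<\Im s<b_2\}$. The first homology of this pullback is generated by that of a fibre, so on an infinite cyclic cover $\tilde X$ we have $\av(\cdot,K)=d\mu$. The map
\[
(s,\mu)\colon\tilde X\to\tilde B\times\R
\]
is onto, and its fibres are the orbits. Over each singular value, the fixed points occur at unit spacing in $\mu$. The deck group of $\tilde X\to X$ is $\Z^2$. For some real $c_0$, it acts by
\begin{equation}\label{eq:deck}
(s,\mu)\mapsto(s+l\varpi,\ \mu+lc_0+j),\qquad (l,j)\in\Z^2 .
\end{equation}

For $w=\sigma+it\in\C/2\pi i\Z$, let $e^w\cdot p$ denote the time-one flow of $-\sigma JK+tK$ from $p$. Put
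\[
\rho=|K|_g^2,\qquad \cK(w)=\frac{\coth(w/2)-\operatorname{sign}\sigma}{4\pi},\qquad h(p)=\int\cK(w)\,\rho(e^{-w}\cdot p)\,d\sigma\,dt,\qquad \nu=\mu+h .
\]
The kernel $\cK$ is integrable, decays like $e^{-|\sigma|}$ and has zero average in $t$. Convolution with $\cK$ inverts $\partial_\sigma+i\partial_t$ on bounded functions with zero average in $t$. The complex function $h$ is bounded and uniformly continuous on $X$. It measures the failure of $g$ to be invariant, and it need not be small.

\section{Approximate minimal surfaces}\label{sec:approx}

\subsection{Two segments}
To keep our two spheres apart in spite of $h$, we need segments that cross at a very small angle. This is the reason for working over an annulus.

\begin{lemma}\label{lem:segments}
There are non-horizontal segments $I_\pm\subset\tilde B$, oriented upwards, with $|I_-|<|I_+|$, such that:
\begin{enumerate}
\item their endpoints are singular values, and they contain no other singular value;
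\item $I_+$ meets $I_-+l\varpi$ only for $l=0$, and then in one point, interior to both;
\item if $\varphi\neq0$ is the angle from $I_-$ to $I_+$, then $\kappa=(e^{i\varphi}-1)^{-1}$ satisfies $|\Im\kappa|>4(\|h\|_\infty+1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s_1,\dots,s_4\in\tilde B$ represent the singular values, in order of increasing imaginary part. Take $I_+=[s_1,s_4+l_0\varpi]$. For $i=2,3$, the set of integers $l_0$ for which $I_+$ meets $s_i+\varpi\Z$ is empty, a point, or an arithmetic progression of difference at least 2. Difference 2 requires $2\Im s_i=\Im(s_1+s_4)$, so it occurs for at most one $i$. As $\frac12+\frac13<1$, there are arbitrarily large $l_0$ outside both sets.

Let $I_-$ join the translate of $s_2$ immediately to the left of $I_+$ to the translate of $s_3$ immediately to its right. Then (1) and (2) hold. As $l_0\to\infty$, the ratio $|I_-|/|I_+|$ tends to $\Im(s_3-s_2)/\Im(s_4-s_1)<1$, and $\varphi\to0$. Finally, $\Im\kappa=-\frac12\cot(\varphi/2)$.
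\end{proof}

Fix these segments, and translate $s$ so that they cross at $s=0$. For a large integer $n$, lift $I_\pm$ to segments $L_\pm\subset\tilde B\times\R$ joining images of fixed points. We require that $\mu$ increase by $n+O(1)$ along $L_+$ and by $n|I_-|/|I_+|+O(1)$ along $L_-$. Then $L_\pm$ has an equation
\[
s=\theta_\pm(\mu-\mu_\pm),
\]
where $n\theta_\pm$ have non-zero limits and $\theta_-/(\theta_+-\theta_-)\to\kappa$. Raising the top of $L_-$ by 1 changes $\mu_-$ by a fixed number in $(0,1)$. After boundedly many such steps and integer vertical translations, we have
\begin{equation}\label{eq:offset}
0\le\mu_+<1,\qquad \tfrac14\le\mu_--\mu_+\le\tfrac34 .
\end{equation}
If $m'_\pm$ and $m''_\pm$ are the heights of the parts of $L_\pm$ below and above $\mu_\pm$, we set
\[
G_\pm=\frac{m'_\pm m''_\pm}{m'_\pm+m''_\pm}\asymp n,\qquad \eps=n^{-2}.
\]
Constants implicit in $O$, $\lesssim$ and $\asymp$ never depend on $n$, and $o(1)$ refers to $n\to\infty$.

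Near the smooth fibre $s=0$, the flow $e^w$ gives holomorphic coordinates $(z,s)$ on $\tilde X$, with $z\in\C/2\pi i\Z$, $K=\partial/\partial(\Im z)$ and $\Omega=-i\,ds\wedge dz$. Write $\mathcal Z_N=\{|\Re z|\le N\}$, where $N$ is a large constant to be fixed later. For a graph $s=s(z)$, let $\cM[s]\in\C$ be the projection of the mean curvature vector to the $s$-plane along the tangent plane. The fibres are minimal, so
\begin{equation}\label{eq:graph}
\begin{gathered}
\cM[s]=a^{ij}(z,s,\nabla s)\,\partial_{ij}s+b(z,s,\nabla s),\\
a^{ij}(z,s,0)=\rho^{-1}\delta^{ij},\qquad b(z,s,0)=0,\qquad \tau=\frac{2\,\partial_{\bar z}s}{\rho+O(|\nabla s|)} .
\end{gathered}
\end{equation}

\subsection{Circle-invariant spheres}
Here and in Sections \ref{sec:lin} and \ref{sec:tube} we treat one segment at a time, and drop the sign $\pm$ from $L,\theta,G,m',m''$.

\begin{lemma}\label{lem:model}
The set $S=(s,\mu)^{-1}(L)$ is an embedded sphere on which $\Omega-\theta\av$ vanishes. It has an equivariant parametrisation $u_0\colon\PP^1\to S$, where $\PP^1$ has coordinate $e^w$. There are a conformal metric $\hat g$ on $\PP^1$, consisting of a cylinder with metric $|dw|^2$ and two standard caps, and a function $0<r(\sigma)\lesssim1$, such that:
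\begin{enumerate}
\item $u_0^*g\asymp r^2\hat g$, all derivatives of $u_0$ are $O(r)$, and $du_0\circ i-J\circ du_0$ is $O(r/n)$ with all its derivatives;
\item $r(\sigma)\lesssim e^{3|\sigma-\sigma'|/2}r(\sigma')$, and $r\asymp1$ on the caps and for $|\sigma|\le\sqrt n$;
\item if $A(\sigma)$ is the smaller of the two areas into which the circle at $\sigma$ divides $S$, then $1+A(\sigma)\lesssim n\,r(\sigma)^2$;
\item $z\circ u_0=w$ for $|\sigma|\le N+2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The real and imaginary parts of $\Omega-\theta\av$ span a positive 2-plane for the wedge product. They are therefore anti-invariant under a unique almost complex structure $J_\theta=J+O(1/n)$, which is smooth and circle-invariant. The field $Y=-J_\theta K$ commutes with $K$, and satisfies $ds(Y)=\theta\,d\mu(Y)$ and $d\mu(Y)\asymp|K|^2$. So the flow of $\sigma Y+tK$ parametrises $S$ minus its two fixed points $J_\theta$-holomorphically.

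At a fixed point, the linearisation of $Y$ has eigenvalues $1,1,-1,-1$. Near its ends, $S$ is thus an unstable or a stable manifold of $Y$. These are smooth $J_\theta$-holomorphic discs depending smoothly on $\theta$, and $e^{\pm w}$ extends as a holomorphic coordinate on them. Take as caps the parts where $\mu$ is within $\frac12$ of its extreme values. They converge smoothly to embedded discs in the nodal fibres.

Put $r=|K|_{\av}$ on the cylinder, and extend it by constants on the caps. Then (1) follows by differentiating the flow equations. Near a fixed point we have $|Y\log|K|_{\av}|\le\frac32$, and elsewhere $|K|\asymp1$. This gives (2), since $s=O(n^{-1/2})$ for $|\sigma|\le\sqrt n$. If $s_*$ is the singular value at a node, then $|K|^2\gtrsim|s-s_*|$ near that node. Along the cylinder, $A\gtrsim1$ and the distance from $s$ to the singular values is $\gtrsim A/n$. This gives (3). Finally, after a translation of $w$ we have $z\circ u_0=w+O(1/n)$ on compact sets. An equivariant reparametrisation of size $O(1/n)$ on a fixed compact set achieves (4).
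\end{proof}

By Lemma \ref{lem:segments} and \eqref{eq:offset}, the spheres $S_+$ and $S_-$ project to disjoint embedded spheres in $M$. They are pseudoholomorphic and $c_1(M)=0$, so each has self-intersection $-2$.

\section{Perturbation to minimal surfaces}\label{sec:perturb}

We first deform each sphere into one with prescribed mean curvature, supported near $s=0$. We then insert the neck, and choose the prescribed mean curvatures to cancel the error made in cutting it off. Both steps use the following form of the Implicit Function Theorem.

\begin{lemma}\label{lem:ift}
Let $\Phi$ be a $C^1$ map between Banach spaces, defined on the ball of radius $b$. Let $\cL$ be a bounded operator with a right inverse $\mathcal R$ of norm at most $C$. If $\|\Phi(0)\|\le b/2C$ and $\|D\Phi-\cL\|\le1/2C$ on the ball, then $\Phi(\mathcal R\eta)=0$ has a unique solution with $\|\eta\|\le b/C$.
\end{lemma}

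\begin{proof}
The map $\eta\mapsto\eta-\Phi(\mathcal R\eta)$ preserves this ball and contracts by a factor $\frac12$.
\end{proof}

Fix $\alpha\in(0,1)$, and let $k\in\{0,1\}$. For a weight function $W$, we write $\|\cdot\|_{k,W}$ for the supremum over $p$ of $W(p)^{-1}$ times the $C^{k,\alpha}$ norm on the unit ball about $p$. On $\PP^1$ we use the metric $\hat g$, and weights are extended by constants on the caps.

\subsection{The linear problem on the spheres}\label{sec:lin}
For a $(1,0)$-form $\xi$, a 2-form $\eta$ of integral zero and a function $\tau_1$ modulo constants, put
\[
\|\xi\|=\|\xi\|_{k+2,r^{1/2}},\quad
\|\eta\|=\|\eta\|_{k+1,r^{1/2}}+\sup_\sigma r^{-1/2}\Big|\int_{\le\sigma}\eta\Big|,\quad
\|\tau_1\|=\|d\tau_1\|_{k,e^{-|\sigma|/2}} .
\]

\begin{lemma}\label{lem:lin}
The maps $\xi\mapsto d\xi$ and $\tau_1\mapsto\partial\tau_1$ are isomorphisms onto the 2-forms of integral zero and the $(1,0)$-forms, respectively. Moreover $\|\xi\|\lesssim\|d\xi\|$ and $\|\tau_1\|\lesssim\|\partial\tau_1\|_{k,e^{-|\sigma|/2}}$.
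\end{lemma}

\begin{proof}
The first assertion is the Dolbeault cohomology of $\PP^1$. Write $\xi=-iv\,dw$ and $d\xi=\eta_0\,d\sigma\wedge dt$, so that $\eta_0=(\partial_\sigma+i\partial_t)v$. If $v^0$ is the average of $v$ in $t$, then
\begin{equation}\label{eq:cauchy}
v^0(\sigma)=\frac1{2\pi}\int_{\le\sigma}d\xi,\qquad v-v^0=\cK*\eta_0 .
\end{equation}
By Lemma \ref{lem:model}(2), the weight $r^{1/2}$ grows at exponential rate at most $\frac34<1$. Hence $|v|\lesssim r^{1/2}\|d\xi\|$. This also bounds $\xi$ in $L^1$ on the caps, and interior elliptic estimates give the first inequality. In the same way, the non-invariant part of $\tau_1$ and the derivative of its average are bounded by $e^{-|\sigma|/2}$ times the norm of $\partial\tau_1$. This gives the second.
\end{proof}

\subsection{Spheres with prescribed mean curvature}\label{sec:tube}
For a function $f$ on a flat cylinder, write $[f]=\frac1{2\pi}\int f$. Let $\beta(\mu)$ be the piecewise linear function that equals 1 at $\mu_\pm$ and vanishes at and beyond the ends of $L$. Its Lipschitz constant is $O(1/n)$.

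\begin{proposition}\label{prop:tube}
Fix $C_0$ and let $n$ be large. For each complex function $f$ supported in $\mathcal Z_{N+1}$ with $\|f\|_{C^{k,\alpha}}\le C_0\eps$, there is an embedded sphere $S(f)\subset\tilde X$, homotopic to $S$ and depending smoothly on $f$, with the following properties.
\begin{enumerate}
\item Over $\mathcal Z_{N+2}$, the sphere $S(f)$ is the graph of a function $s_f$. It is minimal except over the support of $f$, and
\[
\|s_f\|_{C^{k+2,\alpha}}=O(1/n),\qquad \|\cM[s_f]-f\|_{C^{k,\alpha}}=O(\eps/n),\qquad s_f=s_0-G[f]+o(1/n).
\]
These estimates also hold after differentiation with respect to $f/\eps$.
\item On all of $S(f)$ we have $\tau=\theta+O(\eps)$ and
\begin{equation}\label{eq:shape}
s=\theta(\nu-\mu_\pm)-G[f]\,\beta(\mu)+o(1/n).
\end{equation}
\item There is a constant $c_f$ such that $s_f=s_0+c_f+O(\eps)$ on $\mathcal Z_{N+2}$, and
\[
\mathcal E_\theta(S(f))=\pi|c_f|^2/G+O(\eps^2).
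\]
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{The equations.} Choose a transversal bundle along $S$ and an exponential map as follows. Over $\mathcal Z_{N+2}$ they are the $s$-plane and addition in the coordinate $s$. Outside a fixed compact set they are the normal bundle and the exponential map of $g$. A section $V$ of this bundle is determined by
\[
\xi=(u_0^*\iota_V\Omega)^{1,0}=-iv\,dw,
\]
and we have $|\xi|_{\hat g}\asymp r|V|$ and $ds(V)=v+O(|v|/n)$. Put $u=\exp V$ and $\tau=\theta+\tau_1-\langle\tau_1\rangle_u$, where $\langle\cdot\rangle_u$ is the mean with respect to $u^*\omega$. We look for a zero of
\[
\Phi(\xi,\tau_1)=\Big(u^*\Omega-\tau\,u^*\omega,\ \ 4\big(\partial_u\zeta(\tau)\big)^{1,0}-f\,dw\Big).
\]
The first component has integral zero. In the domain and in the target we use the norms of Lemma \ref{lem:lin}, multiplied by $n$ in the first factor and by $n^2$ in the second. The value
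\[
\Phi(0)=-\big(\theta\,u_0^*(\omega-\av),\ f\,dw\big)
\]
is bounded, because $u_0^*(\omega-\av)$ has integral zero over every invariant domain. We compare $D\Phi$ with
\[
\cL(\xi,\tau_1)=\big(d\xi-(\tau_1-\langle\tau_1\rangle_{u_0})\,u_0^*\omega,\ \ 2\partial\tau_1\big).
\]
By Lemma \ref{lem:model}(3), integration from the nearer end shows that
\begin{equation}\label{eq:flux}
\|\eta\|\lesssim n\|\eta\|_{k+1,r^2}\quad\text{whenever }\textstyle\int\eta=0 .
\end{equation}
So the triangular operator $\cL$ has a uniformly bounded inverse.

We claim that $\|D\Phi-\cL\|=O(n^{-1/4})$ on every fixed ball. On such a ball, $|\xi|/r^2\lesssim r^{-3/2}/n\lesssim n^{-1/4}$, and the same holds for derivatives. The variation of $u^*(\Omega-\theta\omega)$ in a direction $\dot\xi$ is exact, with primitive
\begin{equation}\label{eq:primitive}
u^*\iota_{\dot u}(\Omega-\theta\omega)=\dot\xi+O\big(r^{-2}|\xi|_{C^1}+n^{-1}\big)|\dot\xi| .
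\end{equation}
By Stokes' theorem, this controls the partial integrals in the norm. For the H\"older part, rescale by $r$. By Lemma \ref{lem:model}(1), $r^{-2}u^*(\Omega-\theta\omega)$ is a uniformly smooth function of the 1-jet of $\xi/r^2$, which gives the same relative error. Next, on unit vectors, the variation of $(\tau_1-\langle\tau_1\rangle_u)u^*\omega$ differs from the corresponding term of $\cL$ by a form of integral zero and size $O(n^{-1/4}\eps r^2)$. So \eqref{eq:flux} applies. Finally, the conformal structure of $u$ and its variation differ from the standard one and from zero by $O(n^{-1/4})$, and $\zeta(\tau)=\tau/2+O(|\tau|^3)$. This handles the second component and proves the claim.

Lemma \ref{lem:ift} now gives a solution
\begin{equation}\label{eq:solution}
(\xi,\tau_1)=-\cL^{-1}\Phi(0)+O(n^{-1/4}),
\end{equation}
and the same estimate for its derivative in $f/\eps$. The first equation says that $\tau$ is the slope of $u$. The second says that $u$ is minimal where $f=0$. Over $\mathcal Z_{N+2}$ it reads $\mathcal A(z,s_f,\nabla s_f)\cM[s_f]=f$ for a smooth matrix $\mathcal A$, and $\mathcal A(z,s,0)=1$ by \eqref{eq:graph}.

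Suppose that $u(p)=u(p')$. Then $u_0(p)$ and $u_0(p')$ are at distance $o(r)$, so their values of $\mu$ differ by $o(r^2)$. On the cylinder $\partial_\sigma\mu\asymp r^2$, and the orbits and the caps are uniformly embedded at scale $r$. Thus $p$ and $p'$ are at $\hat g$-distance $o(1)$, and so they are equal.

\emph{Proof of (1) and (2).} We compute $-\cL^{-1}\Phi(0)$. Up to a constant, its second component is $\tau_1=[f]\,\mathbf 1_{\sigma>0}+O(\eps e^{-|\sigma|/2})$, whose mean is $[f]m''/(m'+m'')+O(\eps/n)$. Since $u_0^*\av=d\mu\wedge dt$, formula \eqref{eq:cauchy} gives
\[
v^0=-G[f]\,\beta(\mu)+O(\eps),\qquad v-v^0=\theta\,\cK*(\rho\circ u_0)+O(\eps).
\]
For bounded $w$, the point $u_0(w_0-w)$ is within $O(1/n)$ of $e^{-w}\cdot u_0(w_0)$, uniformly in $w_0$. Hence $\cK*(\rho\circ u_0)=h\circ u_0+o(1)$. Also $s\circ u=s\circ u_0+ds(V)+O(|V|^2)$, and $|V|^2\lesssim n^{-3/2}$. Together with \eqref{eq:solution}, this proves (1) and (2).

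\emph{Proof of (3).} For $|\sigma|\le\sqrt n$ we have $r\asymp1$ and $\xi=O(1/n)$. There the first equation gives $d\xi=\theta u_0^*(\omega-\av)+O(\eps)$. By \eqref{eq:cauchy}, on $\mathcal Z_{N+2}$ the function $v-v^0$ is therefore independent of $f$ up to $O(\eps)$.

Let $\tau'$ and $\tau''$ be the values of $\tau$ at the lower and upper poles. On the corresponding halves, $\tau$ differs from them by $O(\eps e^{-|\sigma|/2})$. Integrate the first equation over each side of a circle with $|\sigma|\le N+2$. By \eqref{eq:primitive},
\[
v^0(\sigma)=m'(\tau'-\theta)+O(\eps)=-m''(\tau''-\theta)+O(\eps).
\]
Put $c_f=m'(\tau'-\theta)$. For $f=0$ the function $\zeta(\tau)$ is antiholomorphic, so $\tau\equiv\theta$ and $c_f=0$. This gives the first assertion. By \eqref{eq:excess}, the excess is $\pi m'|\tau'-\theta|^2+\pi m''|\tau''-\theta|^2+O(\eps^2)$, which gives the second.
\end{proof}

In particular, $S_+(0)$ and $S_-(0)$ are holomorphic, for two different complex structures.

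\subsection{The neck}\label{sec:neck}
Let $s_0^\pm$ be the graph functions of $S_\pm(0)$. From now on $G=G_++G_-$. By \eqref{eq:shape}, the difference $D=s_0^+-s_0^-$ satisfies
\[
D(z)=(\theta_+-\theta_-)\big(\nu(z,0)-\mu_++\kappa(\mu_--\mu_+)\big)+o(1/n).
\]
By Lemma \ref{lem:segments}(3) and \eqref{eq:offset}, the imaginary part of the last bracket exceeds 1 in absolute value. Since $\mu(z,0)$ grows linearly in $\Re z$, for large $n$ we have
\begin{equation}\label{eq:proper}
n|D(z)|\asymp1+|\Re z|\quad\text{on }\mathcal Z_N,
\end{equation}
with constants independent of $N$. For $q\in\mathcal Z_N$, write $\rho=\rho(q,0)$ and set
\[
\mathbf e(q)=\frac{\rho\,D(q)}{\eps G},\qquad P_0(q)=\frac{G_-s_0^+(q)+G_+s_0^-(q)}{G}.
\]
Then $|\mathbf e|\asymp1$, the function $\mathbf e$ is uniformly Lipschitz, and
\begin{equation}\label{eq:balance}
s_0^\pm(q)-P_0(q)=\pm\,G_\pm\eps\,\mathbf e/\rho .
\end{equation}

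Let $\delta>0$ be small, and put $T=\log(\delta/\eps)$. We choose $N$, then $\delta$, then $n$. Below, only constants written $O_\delta$, and the rate in $o(1)$, may depend on $\delta$. The centre of the neck will be a point, in the coordinates $(z,s)$, of the compact set
\[
\mathcal Y=\{y=(q,P):\ q\in\mathcal Z_N,\ |P-P_0(q)|\le\delta/n\}.
\]

Give $\C^2$ the constant metric $g_{(q,0)}$. Let $\mathbf n$ be the vector orthogonal to $\C\times\{0\}$ whose second component is $\mathbf e$. Consider the catenoid
\begin{equation}\label{eq:catenoid}
(\lambda,\vartheta)\mapsto\lambda\mathbf n+\rho^{-1/2}|\mathbf n|\cosh\lambda\,(e^{i\vartheta},0).
\end{equation}
Its ends are graphs over the first factor. Choose a parametrisation $\Gamma$ which equals \eqref{eq:catenoid} for $|\lambda|\le1$ and, for $\pm\lambda\ge\lambda_0$ with $\lambda_0$ large, has the form
\[
\Gamma=(Z,\gamma_\pm),\qquad Z=e^{|\lambda|+i\vartheta},\qquad \gamma_\pm=\pm\mathbf e|\lambda|+\mathrm{const}+O(|\lambda|e^{-|\lambda|}).
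\]
Choose a transversal bundle $E$ equal to $\{0\}\times\C$ for $|\lambda|\ge\lambda_0$. These choices are made smoothly in $(q,\mathbf e)$, which ranges over a compact set. Let $R(\lambda)$ be smooth, even and positive, and equal to $e^{|\lambda|}$ for $|\lambda|\ge1$.

For a function $v$ on an end, let $v^T$ be its mean on $|\lambda|=T$. Its \emph{truncation} is $v^T+\chi(v-v^T)$, where $\chi$ is a cut-off equal to 1 for $|\lambda|\le T-2$ and to 0 for $|\lambda|\ge T-1$. Let $\hat\Gamma$ and $\hat\gamma_\pm$ result from truncating $\gamma_\pm$.

Our unknowns on the cylinder $|\lambda|\le T$ are a section $U$ of $E$, constant on each end for $|\lambda|\ge T-1$, and functions $F_\pm$ supported in $T-2\le\pm\lambda\le T-1$. Define
\[
f_\pm(q+\eps Z)=\frac{F_\pm}{\rho\,\eps R^2},\qquad\text{so that}\qquad f_\pm=O_\delta(\eps),\quad [f_\pm]=\frac{\eps}{\rho}[F_\pm].
\]
Let $s_\pm$ be the graph function of $S_\pm(f_\pm)$, and put $v_\pm=\hat\gamma_\pm+U$ on the ends. Take cut-offs $\chi_\pm$ equal to 0 for $\pm\lambda\le\lambda_0$ and to 1 for $\pm\lambda\ge\lambda_0+1$. The neck is the map
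\[
u=y+\eps(\hat\Gamma+U)+\sum_\pm\chi_\pm\cdot\big(0,\ s_\pm(q+\eps Z)-s_\pm(q)\big).
\]
Suppose that the matching conditions
\begin{equation}\label{eq:match}
s_\pm(q)=P+\eps v_\pm^T
\end{equation}
hold. Then the ends of $u$ are the graphs of $s_\pm+\eps(v_\pm-v_\pm^T)$. So we may replace the two discs of $S_\pm(f_\pm)$ over $|z-q|\le\delta$ by the neck. The result is an immersed sphere in the class $[S_+]-[S_-]$.

Let $H^E$ be the projection of the mean curvature of $u$ to $E$ along the tangent plane. Define
\[
\mathcal F=\rho\,\eps R^2H^E\quad\text{for }|\lambda|\le\lambda_0+2,\qquad
\mathcal F=\rho\,\eps R^2\cM[s_\pm+\eps(v_\pm-v_\pm^T)]\quad\text{for }\pm\lambda\ge\lambda_0+3,
\]
and interpolate between these by a cut-off. Under \eqref{eq:match} the two expressions agree. In any case, $\mathcal F$ vanishes for $|\lambda|\ge T-1$.

\subsection{The linear problem on the neck}
Let $\cJ$ be the linearisation of $\rho R^2H^E$ at the flat catenoid $\Gamma$. On the ends, $\cJ U=\Delta U+O(e^{-|\lambda|})(|\nabla U|+|\nabla^2U|)$, where $\Delta=\partial_\lambda^2+\partial_\vartheta^2$. Fix an even bump function $\psi(\lambda)\ge0$ supported in $[-1,1]$. For $\Lambda\in\C^2$, let $\Lambda^E$ be its projection to $E$ along the tangent plane of $\Gamma$. Define
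\[
\cL(U,F_\pm,\Lambda)=\Big(\cJ U+F_++F_--\psi\Lambda^E,\ \ -\frac{G_\pm}{n\rho}[F_\pm]\Big).
\]
The first factor of the target consists of sections vanishing for $|\lambda|\ge T-1$. We give it the norm $\|\cdot\|_{k,W}$, where
\[
W=e^{-|\lambda|/2}+e^{(|\lambda|-T)/2}.
\]
Note that $\int_{-T}^T W\,d\lambda\lesssim1$, $W\gtrsim n^{-1/2}$ and $\eps R\lesssim\delta W$. We measure $F_\pm$ in $C^{k,\alpha}$. The norm of $U$ is its $C^{k+2,\alpha}$ norm on $|\lambda|\le\lambda_0+1$, plus $\|\nabla U\|_{k+1,1}+\|\Delta U\|_{k,W}$ on the ends. Thus $U$ may grow linearly in $\lambda$.

\begin{lemma}\label{lem:necklin}
The operator $\cL$ has a right inverse, the same for $k=0,1$, which is bounded and Lipschitz in $q$, uniformly in $n$ and $\delta$.
\end{lemma}

\begin{proof}
We first solve $\cJ U=\eta+\psi\Lambda^E$ on the whole catenoid, with $\eta$ extended by zero. Use the coordinates \eqref{eq:catenoid}. Let $U_1$ and $U_2$ be the normal components of $U$ tangent and orthogonal to the 3-space containing the catenoid. The equation becomes
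\begin{align*}
(\Delta+2\sech^2\lambda)U_1&=\eta_1+\tilde\psi\,(\Lambda_1\sech\lambda\cos\vartheta+\Lambda_2\sech\lambda\sin\vartheta+\Lambda_3\tanh\lambda),\\
\Delta U_2&=\eta_2+\tilde\psi\,\Lambda_4 .
\end{align*}
Here $\tilde\psi$ is $\psi$ times a positive even function. The $\eta_i$ are bounded in $C^{k,\alpha}$, and their $\vartheta$-averages are bounded in $L^1(\R)$. On the ends, the changes of coordinates and of frame are translations and constants up to $O(|\lambda|e^{-|\lambda|})$.

On bounded H\"older functions with zero $\vartheta$-average, $\Delta$ is invertible. The operator $\Delta+2\sech^2\lambda$ is a compact perturbation of it, with kernel and cokernel spanned by $\sech\lambda\cos\vartheta$ and $\sech\lambda\sin\vartheta$. A choice of $\Lambda_1,\Lambda_2$ removes the cokernel. For the averages, solve the ordinary differential equations with zero data at $\lambda=0$. By Gronwall's inequality, the solutions have bounded derivative. Now truncate $U$, and let $F_++F_-$ be the resulting error. This is a bounded right inverse for the first component of $\cL$.

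To adjust the second component, we use four rotationally symmetric solutions with $\eta=0$. They are $U_1=\lambda\tanh\lambda-1$, the odd solution $U_1$ with $\Lambda_3=1$, $U_2=\lambda$, and the even solution $U_2$ with $\Lambda_4=1$. The second and the fourth have slopes $\int_0^\infty\tilde\psi\tanh^2\lambda\,d\lambda>0$ and $\int_0^\infty\tilde\psi\,d\lambda>0$ at $+\infty$. So linear combinations realise the asymptotics $U\sim b_\pm|\lambda|+\mathrm{const}$ for arbitrary $b_\pm\in\C$. Truncating them gives $[F_\pm]=b_\pm+o(1)$. Since $G_\pm\asymp n$, we obtain a bounded right inverse of $\cL$.

Finally, $\cL$ is uniformly Lipschitz in $q$. Neumann series give Lipschitz right inverses on discs of a fixed size, and we combine these by a partition of unity.
\end{proof}

\subsection{The non-linear problem}

\begin{proposition}\label{prop:family}
Let $\delta$ be small and $n$ large. For each $y\in\mathcal Y$ there is a solution of \eqref{eq:match} and $\mathcal F=\psi\Lambda^E$, with $\|U\|=O(\delta)$ and $F_\pm$ bounded. The resulting sphere $\Sigma_y$ depends continuously on $y$. If $\Area(\Sigma_y)$ has a local minimum at an interior point $y$ of $\mathcal Y$, then $\Sigma_y$ is minimal.
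\end{proposition}

\begin{proof}
On $T-2\le\pm\lambda\le T-1$ put $F^0_\pm=\mp\mathbf e\,\Delta\big(\chi\cdot(|\lambda|-T)\big)$. Then $[F^0_\pm]=\pm\mathbf e$. With $x=(U,F_\pm-F^0_\pm,\Lambda)$, let
\[
\Phi_y(x)=\big(\mathcal F-\psi\Lambda^E,\ \ n(s_\pm(q)-P-\eps v_\pm^T)\big).
\]
Let $\mathcal F_0(U)$ be $\rho R^2H^E$ for the surface $\hat\Gamma+U$ in the constant metric. We claim that, in local H\"older norms,
\begin{equation}\label{eq:error}
\mathcal F=\mathcal F_0(U)+F_++F_-+O(\eps R)+O_\delta(T/n),
\end{equation}
and that the same holds for the derivative in $x$.

For bounded $\lambda$ this is clear, because $\eps^{-1}(s_\pm(q+\eps Z)-s_\pm(q))=O_\delta(1/n)$. On the ends we use \eqref{eq:graph}, with $|\nabla_Zv_\pm|\lesssim R^{-1}$, $|\nabla_Z^2v_\pm|\lesssim R^{-2}$ and $|v_\pm|\lesssim T$. There are three contributions.
\begin{itemize}
\item The term $\rho\eps R^2\cM[s_\pm]$ equals $F_\pm+O_\delta(1/n)$, by Proposition \ref{prop:tube}(1).
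\item The term $\rho R^2a^{ij}\partial_{Z_iZ_j}v_\pm$ becomes $\mathcal F_0(U)$ when $a^{ij}$ is evaluated at $(q,0,\nabla_Zv_\pm)$. This changes the arguments of $a^{ij}$ by $O(\eps R)+O_\delta(1/n)$.
\item The rest is $\rho\eps R^2$ times the change of $a^{ij}\partial_{ij}s_\pm+b$ caused by the change of arguments. That change is $O(R^{-1})+O_\delta(\eps T/n)$.
\end{itemize}
The same bounds apply to variations of $U$ and $F_\pm$. This proves the claim.

Next, $\mathcal F_0(0)+F_+^0+F_-^0$ is supported where we truncate, and it is $o(1)$ there. Since $|\nabla_ZU|\lesssim R^{-1}\|U\|$, we also have $\|D\mathcal F_0-\cJ\|\lesssim\|U\|+o(1)$. The errors in \eqref{eq:error} have weighted norm $O(\delta)+o(1)$. By Proposition \ref{prop:tube}(1) and \eqref{eq:balance}, the second component of $\Phi_y(0)$ is $n(P_0-P)+o(1)$, and its derivative agrees with that of $\cL$ up to $o(1)$. Altogether, for small $\|x\|$,
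\[
\|\Phi_y(0)\|\lesssim\delta+o(1),\qquad \|D\Phi_y(x)-\cL\|\lesssim\delta+\|x\|+o(1).
\]
Lemmas \ref{lem:ift} and \ref{lem:necklin} give a solution $x(y)=O(\delta)$. By uniqueness it is the same for $k=0$ and $k=1$.

We now vary $y$. Moving $q$ translates $f_\pm$ and the argument of $s_\pm$, which costs one derivative. So we use the bound on $x$ for $k=1$, and estimate differences for $k=0$. For fixed $x$, the first component of $\Phi_y(x)$ has Lipschitz constant $O_\delta(1)$ in the unweighted norm, and hence $O_\delta(n^{1/2})$ in the weighted one. The second has Lipschitz constant $O_\delta(n)$. Since $x(y)$ comes from a uniform contraction, its Lipschitz constant is $O_\delta(n)$. Consequently, on $|\lambda|\le1$,
\[
u_{y'}-u_y=y'-y+O_\delta(|y'-y|/n).
\]

For fixed $n$, the spheres $\Sigma_y$ have parametrisations which are Lipschitz in $y$ with values in $C^1$. The mean curvature of $\Sigma_y$ is supported in $|\lambda|\le1$. There it equals $(\rho\eps R^2)^{-1}\psi\,(\Lambda^\perp+O(\delta|\Lambda|))$, where $\perp$ denotes the component normal to the catenoid. No constant vector is tangent to an open piece of the catenoid, so $\int\psi|\Lambda^\perp|^2\gtrsim|\Lambda|^2$. The first variation formula gives, for some $c>0$,
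\[
\Area(\Sigma_{y+t\Lambda})\le\Area(\Sigma_y)-c\,\eps t|\Lambda|^2+o(t)\qquad\text{as }t\downarrow0 .
\]
At an interior local minimum we therefore have $\Lambda=0$. Then $\Sigma_y$ is minimal, and it is smooth by elliptic regularity.
\end{proof}

\subsection{Area estimates}
The terms of order $n^{-3}$ in the next expansion locate the neck. The logarithmic correction is needed for embeddedness.

\begin{lemma}\label{lem:area}
For $y=(q,P)\in\mathcal Y$,
\[
\Area(\Sigma_y)=2\pi(|L_+|+|L_-|)+\frac{\pi}{G}\big(|D(q)|-\eps T|\mathbf e(q)|\big)^2+\frac{\pi G}{G_+G_-}|P-P_0(q)|^2+O(\delta\eps^2T).
\]
\end{lemma}

\begin{proof}
Cut $\Sigma_y$ along $\lambda=0$ into discs $\Sigma^\pm$, oriented like $S_\pm$. Adding a disc of area $O(\eps^2)$ makes $\Sigma^\pm$ a cycle homologous to $S_\pm$, and $\int_{S_\pm}\omega_{\theta_\pm}=2\pi|L_\pm|$. So it suffices to compute $\mathcal E_{\theta_\pm}(\Sigma^\pm)$.

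The region of bounded $\lambda$ contributes $O(\eps^2)$. On the end, \eqref{eq:graph}, Proposition \ref{prop:tube}(2) and $\|U\|=O(\delta)$ give
\[
|\tau-\theta_\pm|=\frac{|\mathbf e|+O(\delta+R^{-1/2})}{\rho R}+O_\delta(\eps),\qquad dA=\big(1+O(\delta+R^{-1})\big)\rho\,\eps^2R^2\,d\lambda\,d\vartheta .
\]
By \eqref{eq:excess}, the end contributes $\pi\eps^2T|\mathbf e|^2/\rho+O(\delta\eps^2T)$.

By Proposition \ref{prop:tube}(3), the rest contributes $\pi|c_{f_\pm}|^2/G_\pm+O_\delta(\eps^2)$. The matching conditions give
\[
c_{f_\pm}=P-s_0^\pm(q)\pm\eps T\mathbf e+O(\delta\eps T).
\]
Using \eqref{eq:balance} and $|P-P_0|\le\delta/n$, we obtain
\[
|c_{f_\pm}|^2/G_\pm=|P-s_0^\pm(q)|^2/G_\pm-2\eps^2T|\mathbf e|^2/\rho+O(\delta\eps^2T).
\]
The total excess is therefore
\[
\frac{\pi|D(q)|^2}{G}+\frac{\pi G}{G_+G_-}|P-P_0|^2-\frac{2\pi\eps^2T|\mathbf e|^2}{\rho}+O(\delta\eps^2T).
\]
Substitute $\eps|\mathbf e|/\rho=|D(q)|/G$ and complete the square. The extra term $O(\eps^2T^2/n)$ is negligible.
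\end{proof}

\begin{theorem}\label{thm:main}
Let $g$ be any hyperk\"ahler metric on the K3 manifold $M$, scaled as in Proposition \ref{prop:fibration}. For every sufficiently large $n$ there is a minimal surface $\Sigma_n\subset M$ with the following properties:
\begin{enumerate}
\item $\Sigma_n$ is an embedded $2$-sphere;
\item $[\Sigma_n]=[S_+]-[S_-]$, and this class has self-intersection $-4$;
\item the positive Gauss lift of $\Sigma_n$ has degree $1$;
\item $\Sigma_n$ is unstable;
\item $\Area(\Sigma_n)=2\pi(|L_+|+|L_-|)+O(n^{-3})$, and $\int_{\Sigma_n}\omega\asymp n$.
\end{enumerate}
In particular, the $\Sigma_n$ represent infinitely many homology classes.
\end{theorem}

\begin{proof}
Let $y=(q,P)$ minimise $\Area(\Sigma_y)$ over $\mathcal Y$. By Lemma \ref{lem:area}, we have $P=P_0(q)+o(1/n)$ and $|D(q)|\le|D(0)|+o(1/n)$. By \eqref{eq:proper}, $q\in\mathcal Z_{N_0}$ for some $N_0$ independent of $N$ and $\delta$. Choose $N>N_0$ so large that $\mathcal Z_N$ contains every $z$ for which $\mu(z,0)$ is within $2\|h\|_\infty+1$ of $\mu(\mathcal Z_{N_0}\times\{0\})$. Then $y$ is an interior point. By Proposition \ref{prop:family}, the projection $\Sigma_n$ of $\Sigma_y$ to $M$ is an immersed minimal sphere.

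Property (2) follows from the last paragraph of Section \ref{sec:approx}. Property (5) follows from Lemma \ref{lem:area} and $|I_-|<|I_+|$. For (4), recall that the catenoid has a compactly supported normal field with negative second variation. On the support of this field, $\Sigma_y$ rescaled by $\eps^{-1}$ is $O(\delta)$-close to the catenoid in $C^2$, and the rescaled metric converges smoothly to a flat one. So $\Sigma_n$ is unstable for small $\delta$. Property (3) follows from (1), (2) and \eqref{eq:webster}. It remains to prove (1).

\emph{Distinct deck translates do not meet.} The neck moves points by $O(\eps T)$, so \eqref{eq:shape} holds on the discs $\Sigma^\pm$. In particular, $s(\Sigma^\pm)$ lies within $O_\delta(1/n)$ of $I_\pm$. Suppose that $p,p'\in\Sigma_y$, and that $p'$ is the image of $p$ under the transformation $(l,j)$ of \eqref{eq:deck}. Lemma \ref{lem:segments} forces $l=0$. Then $s(p')=s(p)$ and $\nu(p')=\nu(p)+j$.

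If $p$ and $p'$ lie in the same disc, \eqref{eq:shape} gives $\theta_\pm j=O_\delta(\eps|j|)+o(1/n)$. Hence $j=0$.

If $p\in\Sigma^+$ and $p'\in\Sigma^-$, then $s(p)=O_\delta(1/n)$. So $\mu(p)$ and $j$ are bounded, and $\beta=1+o(1)$ at both points. Subtract from \eqref{eq:shape} the same formula at the waist of the neck. This gives
\[
\theta_+\big(\nu(p)-\nu(y)\big)=\theta_-\big(\nu(p)+j-\nu(y)\big)+o(1/n),
\]
that is, $\nu(p)-\nu(y)=\kappa j+o(1)$. The imaginary part of the left side is at most $2\|h\|_\infty<|\Im\kappa|$ in absolute value. Hence $j=0$. Moreover $|\mu(p)-\mu(y)|\le2\|h\|_\infty+o(1)$, so $z(p)\in\mathcal Z_N$.

\emph{The two discs meet only along the waist.} Fix $\lambda_1$ large, independently of $\delta$. For small $\delta$, the part $|\lambda|\le\lambda_1$ of the neck is embedded, because it is $C^1$-close to a piece of the catenoid. Each $\Sigma^\pm$ is embedded in $\tilde X$, because $S_\pm(f_\pm)$ is embedded and the ends of the neck are graphs. It remains to exclude an intersection of $\Sigma^+$ and $\Sigma^-$ over a point $z\in\mathcal Z_N$ with
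\[
\lambda:=\min\{T,\ \log(|z-q|/\eps)\}\ge\lambda_1 .
\]
There the two sheets are $P+s_\pm(z)-s_\pm(q)+\eps v_\pm$. An intersection would give
\begin{equation}\label{eq:meet}
\big(s_+(z)-s_+(q)\big)-\big(s_-(z)-s_-(q)\big)=-2\eps\lambda\big(\mathbf e(q)+O(\delta+\lambda^{-1})\big).
\end{equation}

If $\lambda\le T/2$, the left side is $O_\delta(\eps e^\lambda/n)$. This is $o(\eps\lambda)$, because $e^{T/2}\le n$. So \eqref{eq:meet} is impossible for $\lambda_1$ large and $\delta$ small.

If $\lambda\ge T/2$, then by Proposition \ref{prop:tube}(3) the left side is $D(z)-D(q)+O_\delta(\eps)$. Since $\mathbf e(q)$ is a positive multiple of $D(q)$, we get
\[
|D(z)|\le|D(q)|-\eps T|\mathbf e(q)|+O(\delta\eps T).
\]
On the other hand, the area of $\Sigma_y$ is at most that of the sphere with neck at $(z,P_0(z))$. By Lemma \ref{lem:area}, with $|D|\asymp1/n$ and $G\asymp n$,
\[
|D(q)|-\eps T|\mathbf e(q)|\le|D(z)|-\eps T|\mathbf e(z)|+O(\delta\eps T).
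\]
The two inequalities give $|\mathbf e(z)|=O(\delta)$. For small $\delta$ this contradicts $|\mathbf e|\asymp1$. Hence $\Sigma_n$ is embedded.
\end{proof}

\section{Applications}\label{sec:appl}

\subsection{Stable and unstable spheres for one metric}
The stable and the unstable spheres compared in \cite{FT} are obtained for different K3 metrics. Theorem \ref{thm:main} applies in particular to the metrics of \cite[Theorem 7.1]{Fo}, which contain a strictly stable minimal sphere of self-intersection $-4$.

\begin{corollary}
There are hyperk\"ahler metrics on the K3 manifold that contain both a strictly stable minimal sphere and infinitely many unstable ones, all with self-intersection $-4$ and positive Gauss lift of degree $1$.
\end{corollary}

\subsection{Fueter maps}
Parametrise a minimal sphere of degree 1 by the inverse of its Gauss lift. Its radial extension $\R^3\setminus\{0\}\to M$ solves the Fueter equation $\sum_iJ_i\,\partial_{x_i}f=0$. This extension is a stationary harmonic map on $\R^3$ if and only if the three K\"ahler forms have integral zero over the sphere; see \cite{CL} and \cite[Section 5.4]{FT}. The examples of \cite{FT} are stationary because of their symmetry. By Theorem \ref{thm:main}(5), ours are not.

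\begin{corollary}
Every hyperk\"ahler K3 surface is the target of infinitely many dilation-invariant Fueter maps from $\R^3$ with an isolated singularity at the origin. They have unbounded energy on the unit ball, and they are not stationary.
\end{corollary}

\begin{thebibliography}{MW}
\bibitem[CL]{CL} J. Chen and J. Li, \emph{Quaternionic maps and minimal surfaces}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 4 (2005), 375--388.
\bibitem[ES]{ES} J. Eells and S. Salamon, \emph{Twistorial construction of harmonic maps of surfaces into four-manifolds}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (4) 12 (1985), 589--640.
\bibitem[EM]{EM} A. Eskin and C. McMullen, \emph{Mixing, counting, and equidistribution in Lie groups}, Duke Math. J. 71 (1993), 181--209.
\bibitem[Fi]{Fi} S. Filip, \emph{Counting special Lagrangian fibrations in twistor families of K3 surfaces}, arXiv:1612.08684.
\bibitem[Fo]{Fo} L. Foscolo, \emph{ALF gravitational instantons and collapsing Ricci-flat metrics on the K3 surface}, J. Differential Geom. 112 (2019), 79--120.
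\bibitem[FT]{FT} L. Foscolo and F. Trinca, \emph{Unstable minimal spheres with degree-1 Gauss lift in hyperk\"ahler 4-manifolds}, arXiv:2410.20396.
\bibitem[Hi]{Hi} N. Hitchin, \emph{Compact four-dimensional Einstein manifolds}, J. Differential Geom. 9 (1974), 435--441.
\bibitem[HM]{HM} R. Howe and C. Moore, \emph{Asymptotic properties of unitary representations}, J. Funct. Anal. 32 (1979), 72--96.
\bibitem[Hu]{Hu} D. Huybrechts, \emph{Lectures on K3 surfaces}, Cambridge University Press, 2016.
\bibitem[Ka]{Ka} N. Kapouleas, \emph{Doubling and desingularization constructions for minimal surfaces}, arXiv:1012.5788.
\bibitem[Li]{Li} Y.-S. Lin, \emph{Open Gromov--Witten invariants on elliptic K3 surfaces and wall-crossing}, arXiv:1412.4455.
\bibitem[LO]{LO} J. Lotay and G. Oliveira, \emph{Special Lagrangians, Lagrangian mean curvature flow and the Gibbons--Hawking ansatz}, arXiv:2002.10391.
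\bibitem[Mi]{Mi} M. Micallef, \emph{Stable minimal surfaces in flat tori}, Contemp. Math. 49 (1986), 73--78.
\bibitem[MW]{MW} M. Micallef and J. Wolfson, \emph{Area minimizers in a K3 surface and holomorphicity}, Geom. Funct. Anal. 16 (2006), 437--452.
\bibitem[PT]{PT} S. Picard and F. Trinca, \emph{Special Lagrangian submanifolds and circle collapse on K3}, arXiv:2606.02885.
\bibitem[Se]{Se} A. Sen, \emph{Orientifold limit of F-theory vacua}, Phys. Rev. D 55 (1997), R7345--R7349.
\bibitem[Ve]{Ve} M. Verbitsky, \emph{Ergodic complex structures on hyperk\"ahler manifolds}, Acta Math. 215 (2015), 161--182.
\bibitem[We]{We} S. Webster, \emph{Minimal surfaces in a K\"ahler surface}, J. Differential Geom. 20 (1984), 463--470.
\end{thebibliography}

\end{document}
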